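\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LM}{\mathcal{L}_{\rm Mot}}
\newcommand{\Ho}{{\rm Ho}}
\newcommand{\Cor}{{\rm Cor}}
\newcommand{\Harr}{{\rm Harr}}
\newcommand{\Der}{{\rm Der}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\id}{{\rm id}}
\newcommand{\lra}{\longrightarrow}

\title{Motivic correlators and a presentation\\ of the motivic Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

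\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}

Let $k$ be a subfield of $\C$. The cohomology of a smooth projective variety $X$ over $k$ is pure, but its rational homotopy type is mixed. Goncharov \cite{G2} expressed the action of the motivic Galois group on this homotopy type by \emph{motivic correlators}. These are elements of the motivic Lie coalgebra $\LM$ of $k$, attached to linear combinations of words $\alpha_0\otimes\dots\otimes\alpha_m$ in cohomology classes of $X$. He assumed that an abelian category of mixed motives exists. We use Nori's category, for which the construction is unconditional.

We prove that the correlators span $\LM$, and that all linear relations between them follow from the projection formula for morphisms $f:X\to Y$:
\begin{equation}\label{proj}
\Cor_X\Bigl(\sum\alpha_0\otimes f^*\beta_1\otimes\dots\otimes f^*\beta_m\Bigr)=
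\Cor_Y\Bigl(\sum f_*\alpha_0\otimes\beta_1\otimes\dots\otimes\beta_m\Bigr).
\end{equation}
So the Lie coalgebra of all mixed motives is computed from the cohomology rings of smooth projective varieties and the pull-back maps between them.

This is the infinitesimal form of our main theorem: \emph{the motivic Galois group is the group of all natural automorphisms of the rational homotopy types of simply connected smooth projective varieties.}

\subsection{The motivic Galois group and rational homotopy types}

Varieties are reduced and quasi-projective over $k$. Topological terms refer to their complex points, and cohomology has rational coefficients unless others are shown. Let $\V$ be the category of smooth projective varieties which are connected and simply connected in this sense. Let $A(X)$ be Sullivan's algebra of polynomial forms on $X(\C)$.

For a commutative $\Q$-algebra $R$, let $\Ho_R$ be the homotopy category of commutative DG algebras over $R$. Denote by $\Gamma(R)$ the automorphism group of the functor
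\[
\V^{\rm op}\lra\Ho_R,\qquad X\longmapsto A(X)\otimes R .
\]
An element of $\Gamma(R)$ is a family of homotopy classes of self-equivalences $\varphi_X$ which commute up to homotopy with every $f^*$. The homotopies are not part of the data, and no coherence between them is required.

Let $G$ be Nori's motivic Galois group of $k$. It acts on rational homotopy types, see Section~\ref{setup}. This gives a homomorphism $\iota:G(R)\to\Gamma(R)$.

\begin{theorem}\label{main}
For every commutative $\Q$-algebra $R$ the map $\iota:G(R)\to\Gamma(R)$ is an isomorphism.
\end{theorem}

The action itself is known: see Gartz \cite{Ga} for homotopy groups and Iwanari \cite{Iw} for homotopy types. Carlson, Clemens and Morgan \cite{CCM} found non-split mixed Hodge structures on $\pi_3$ of varieties in $\V$, and Magalh\~aes \cite{Ma} developed an obstruction theory for this phenomenon.

Theorem \ref{main} is analogous to the Ihara/Oda--Matsumoto conjecture, proved by Pop \cite{P}, which recovers ${\rm Gal}(\overline\Q/\Q)$ from geometric fundamental groups. The closest earlier result is due to Ayoub \cite{Ay}. Working with $\infty$-categories, he identifies the motivic Galois group with the automorphisms of suitable completions of the fundamental groups of varieties. The varieties in Theorem \ref{main} have trivial fundamental groups and pure cohomology, and naturality is imposed only in the homotopy category. The last two features make it possible to pass to generators and relations.

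\paragraph{Periods.} Let $\mathcal P$ be the algebra of formal periods of $k$. By a theorem of Nori, ${\rm Spec}\,\mathcal P$ is the $G$-torsor of tensor isomorphisms between the de Rham and Betti realizations \cite[Ch.~13]{HM}. Let $A_{\rm dR}(X)$ be the de Rham realization of the motivic cochain algebra of $X$, recalled in Section~\ref{setup}.

\begin{corollary}\label{periods}
For every commutative $k$-algebra $R$, the $k$-algebra maps $\mathcal P\to R$ correspond bijectively to the isomorphisms $A_{\rm dR}(X)\otimes_kR\cong A(X)\otimes_\Q R$ in $\Ho_R$ which are natural in $X\in\V$.
\end{corollary}

For $k=\Q$ the period conjecture says that $\mathcal P\to\C$ is injective. It is therefore equivalent to the statement that the comparison isomorphisms between the homotopy types of the varieties in $\V$ satisfy no algebraic relations beyond those imposed by functoriality.

\subsection{Generators and relations for the motivic Lie coalgebra}\label{intro3}

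Consider the fiber functor given by the Betti realization of ${\rm gr}^W$. Let $G^u$ be the group of its tensor automorphisms which are trivial on pure motives. The Lie coalgebra $\LM$ is the cotangent space of $G^u$ at the identity. It is an ind-object in the category of pure motives.

Let $B$ be a connected graded commutative algebra and $N$ a graded $B$-module. The Harrison complex is
\[
\Harr(B,N)=\bigoplus_{m\ge1}N\otimes\bigl(B^{>0}[1]^{\otimes m}/\,\text{shuffle products}\bigr),
\]
with the Hochschild differential, which multiplies neighbouring letters in the cyclic order.

Let $f:X\to Y$ be a morphism of smooth projective geometrically connected varieties, with $\dim X=n$. Denote by $C(f)$ the part of the homology of $\Harr(H^*(Y),H^*(X))$ represented by combinations of words $\alpha_0\otimes\beta_1\otimes\dots\otimes\beta_m$ such that
\begin{equation}\label{degree}
m\ge2,\qquad(\deg\alpha_0-1)+\sum_{i=1}^m(\deg\beta_i-1)=2n-2 .
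\end{equation}
We twist it by $\Q(n)$, so that such a word has weight $m-1$. Put $C(X)=C(\id_X)$. Applying $f^*$ to the $\beta_i$ gives a map $f^*:C(f)\to C(X)$. Applying the Gysin map to $\alpha_0$ gives $f_*:C(f)\to C(Y)$.

Following \cite[\S1.5]{G2}, we dualize the action of ${\rm Lie}\,G^u$ on the homotopy type of $X$. The result is the correlator map $\Cor_X:C(X)\to\LM$, defined precisely in Section~\ref{cor}.

\begin{theorem}\label{presentation}
The sequence
\[
\bigoplus_{f:X\to Y}C(f)\xrightarrow{\ f^*-f_*\ }\bigoplus_XC(X)\xrightarrow{\ \Cor\ }\LM\lra0
\]
is exact. Here $X$ and $Y$ may run either through $\V$, or through all smooth projective geometrically connected varieties over $k$.
\end{theorem}

The maps $\Cor_X$ respect the cobracket and the structure of pure motive. So the theorem describes both structures on $\LM$.

\medskip
{\bf Remark.} In \cite{G2} the words are cyclic. For $X\in\V$, Connes' exact sequence and its $\lambda$-decomposition \cite[\S\S4.1, 4.6]{L} identify $C(X)$ with the part of length $\ge3$ of the group of cyclic words used there. We will not need this. We do not compare the real periods of motivic correlators with the integrals of Green currents in \cite{G2}.

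\medskip
For mixed Tate motives over number fields, a presentation by correlators of points on a line is due to Kupers, Rudenko and Sierra; see \cite{KRS}, \cite{Ao}. Theorem \ref{presentation} has many more generators, and applies to all mixed motives over any subfield of $\C$.

\subsection{The plan of the proof}

Nori's group is defined by the cohomology of pairs. A homotopy commutative square does not induce a well defined map of cones, so an element $\varphi\in\Gamma(R)$ has no evident action on relative cohomology. In Section~\ref{def} we embed relative cohomology in the cohomology of a torus bundle over a single variety in $\V$, where $\varphi$ does act. In Section~\ref{retr} we use this twice, with Poincar\'e duality in between, to construct a left inverse $\Theta$ of $\iota$. In Section~\ref{loop} we show that the kernel of $\Theta$ acts trivially on the cohomology of free loop spaces, and deduce that it is trivial. Section~\ref{cor} contains the proof of Theorem \ref{presentation}.

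\section{Nori motives and cochain algebras}\label{setup}

Let $\mathcal M={\rm Rep}(G)$ be the category of Nori motives over $k$ with rational coefficients. A \emph{pair} $(Y,Y')$ is a variety with a closed subvariety. We use the following known facts.

\medskip
(N1) The groups $H^i(Y,Y')$ are representations of $G$. Pull-backs, connecting maps of triples and cross products are equivariant. Let $U$ be smooth and geometrically connected of dimension $d$, with a compactification $X$, and write $H_c^*(U)=H^*(X,X-U)$. The Poincar\'e pairing $H^*(U)\otimes H_c^*(U)\to H_c^{2d}(U)$ is equivariant, and $H_c^{2d}(U)\cong H^1(\Gm)^{\otimes d}$. See \cite[Ch.~9]{HM} and \cite{Tu}.

\medskip
(N2) There is a class of affine pairs, called \emph{very good}, with two properties \cite[\S\S9.2, 9.3]{HM}. First, suppose given $R$-linear automorphisms of $H^i(Y,Y';R)$, for all affine pairs and all $i$, which are compatible with pull-backs, connecting maps and cross products. Then on very good pairs they coincide with a unique $g\in G(R)$. Second, every affine $Y$ has a finite filtration by closed subvarieties $Y_i$ such that $(Y_i,Y_{i-1})$ is very good and has cohomology only in degree $i$.

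It follows that the given automorphisms coincide with $g$ on $H^i(Y;R)$ for every affine $Y$, because of the maps $H^i(Y)\hookrightarrow H^i(Y_i)\twoheadleftarrow H^i(Y_i,Y_{i-1})$.

\medskip
(N3) There is a contravariant functor $X\mapsto\mathcal A(X)$ from smooth varieties to commutative algebras in the $\infty$-category $D^b(\mathcal M)$. Its cohomology objects are the motives $H^i(X)$, and its Betti realization is $A(X)$. It comes from the monoidal realization of Voevodsky motives in Nori motives \cite{CG}, \cite[Theorem 2.2.2]{RT}, \cite{Tu}. For the comparison with polynomial forms see \cite{Iw}.

An element of $G(R)$ is a tensor automorphism of the realization $D^b(\mathcal M)\to D(R)$. So it acts on $A(X)\otimes R\in\Ho_R$, naturally in all smooth $X$, and induces the action (N1) on cohomology. Restricting to $\V$ defines $\iota$.

\medskip
(N4) Objects of $\mathcal M$ have weight filtrations, and ${\rm gr}^W$ is an exact tensor functor to the subcategory $\mathcal M^{\rm pure}$ of direct sums of pure motives. This subcategory is semisimple. Its objects are the summands of sums of motives $H^i(Y)(j)$ with $Y$ smooth projective. See \cite{Ar}, \cite[Ch.~10]{HM}. By the Levi decomposition of $G$, the Betti realization of ${\rm gr}^W$ is isomorphic, as a tensor functor, to the Betti realization.

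\medskip
For Sullivan models we refer to \cite{FHT}. We often omit the coefficients $R$ from cohomology groups on which an $R$-linear automorphism acts.

\section{Deformation spaces of arrangements}\label{def}

\subsection{The deformation space}

\begin{definition}
An \emph{arrangement} $(X;Z)=(X;Z_1,\dots,Z_r)$ is a smooth geometrically connected variety $X$ with closed subvarieties $Z_i\ne X$ satisfying the following condition. There is a cover of $X$ by open sets with \'etale maps to affine space, on each of which every $Z_i$ is either empty or the preimage of a coordinate subspace.
\end{definition}

The members $Z_i$ may be empty or repeated. We write $|Z|=\bigcup Z_i$. Let $\mathcal I_i$ be the ideal of $Z_i$, with $\mathcal I_i^m=\mathcal O_X$ for $m\le0$. Put
\[
D=D(X;Z)={\rm Spec}_X\bigoplus_{m\in\Z^r}\bigl(\mathcal I_1^{m_1}\cap\dots\cap\mathcal I_r^{m_r}\bigr)\,t_1^{-m_1}\cdots t_r^{-m_r},\qquad q:D\to X .
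\]
For $r=1$ this is the deformation to the normal cone. In general it is an algebraic form of the multi-normal deformation of \cite{HPY}; see also \cite{DM}. Its topology resembles that of a moment-angle complex \cite{BP}.

The construction commutes with \'etale base change. Take a chart with coordinates $x_a$, in which $Z_i=\{x_a=0,\ a\in S_i\}$ for $i\in I$ and the other members are empty. A monomial $x^\alpha t^{-m}$ lies in our algebra exactly when $\sum_{a\in S_i}\alpha_a\ge m_i$ for all $i\in I$. So over the chart $D$ has coordinates $u_a,t_i$, where
\begin{equation}\label{chart}
x_a=u_a\prod_{i\in I,\ a\in S_i}t_i,\qquad t_i\ne0\ \text{ for }i\notin I .
\end{equation}
Thus $D$ is smooth and contains $X\times\Gm^r$ as a dense open subset. The arrangement in $X\times X'$ with members $Z_i\times X'$ and $X\times Z'_j$ has deformation space $D\times D'$.

Put $Z_0=\emptyset$ and $t_0=1$. A \emph{morphism of arrangements} $(X;Z)\to(X';Z')$ consists of a morphism $f:X\to X'$ and a map $\nu:\{1,\dots,r'\}\to\{0,\dots,r\}$. We require that $\nu$ take each non-zero value at most once, and that $f(Z_{\nu(j)})\subset Z'_j$. The formulas $x'=f(x)$, $t'_j=t_{\nu(j)}$ then define a morphism $D\to D'$. We call the morphism \emph{strict} if $r=r'$ and $\nu(j)=j$ for all $j$.

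The divisor $\partial_iD=\{t_i=1\}$ is the deformation space of the arrangement with $Z_i$ deleted. The inclusion $\partial_iD\to D$ is induced by a morphism of arrangements, and so is the retraction $D\to\partial_iD$ which forgets $t_i$. Put $\partial D=\bigcup_i\partial_iD$.

We also need the topological model
\[
\mathcal D=\{(x,t)\in X(\C)\times\C^r:\ t_i=0\Rightarrow x\in Z_i\}.
\]
It makes sense for any space with $r$ subspaces, and is functorial for continuous maps which preserve them.

\begin{lemma}\label{top}
(i) The map $D\to\mathcal D$ is a weak equivalence. So are the maps from $\partial D$ and from $\partial D\cup q^{-1}|Z|$ to the corresponding subspaces of $\mathcal D$.

(ii) The inclusions
\[
(D,\partial D)\lra(D,\partial D\cup q^{-1}|Z|)\longleftarrow(X,|Z|)\times(\Gm,1)^r
\]
induce isomorphisms in cohomology. Hence there is an isomorphism of motives
\begin{equation}\label{iso}
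H^{p+r}(D,\partial D)\cong H^p(X,|Z|)\otimes H^1(\Gm)^{\otimes r}.
\end{equation}
It is natural for strict morphisms, and compatible up to sign with cross products and with permutations of the members.

(iii) The map $H^*(D,\partial D)\to H^*(D)$ is injective. Its image consists of the classes which vanish on every $\partial_iD$.

(iv) If $X$ is simply connected and no member is empty, then $D$ is simply connected.
\end{lemma}

\begin{proof}
Let $x\in X(\C)$ and $I=\{i:x\in Z_i\}$. Take a small coordinate polydisc centered at $x$. Over it, multiplying all $u_a$ and $x_a$ in (\ref{chart}) by $s\in[0,1]$ retracts both $D$ and $\mathcal D$ onto $\C^I\times(\C^*)^{I^c}$. The retraction fixes $t$ and preserves the preimage of $|Z|$. Such polydiscs form a basis of the topology of $X(\C)$, so (i) follows from \cite[Theorem 6]{Mc}.

If $I$ is empty, the three pairs in (ii) coincide over the polydisc. If $I$ is not empty, the retraction shows that all three have zero cohomology over it. The Leray spectral sequence over $X$ gives (ii).

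The retraction onto $\partial_iD$ preserves the other divisors $\partial_jD$. Write $\partial_{<i}=\bigcup_{j<i}\partial_jD$. Then
\[
0\to H^*(D,\partial_{<i}\cup\partial_iD)\to H^*(D,\partial_{<i})\to H^*(\partial_iD,\partial_iD\cap\partial_{<i})\to0
\]
is split exact. Now (iii) follows by induction on $i$, applied to all arrangements at once.

The group $\pi_1(D)$ is a quotient of $\pi_1(X\times\Gm^r)$. If $Z_i$ contains a point $x$, the loop in the coordinate $t_i$ is contractible in the fiber of $\mathcal D$ over $x$. This proves (iv).
\end{proof}

\subsection{Approximation by torus bundles}

Let $V=\A^N$. The torus $T=\Gm^{r+1}$ acts on $D\times V^{r+1}$ over $X$ by
\[
t_i\mapsto s_0s_i^{-1}t_i\quad(1\le i\le r),\qquad v_i\mapsto s_iv_i\quad(0\le i\le r).
\]
The next lemma compactifies the usual algebraic approximation to the Borel construction \cite{To}.

\begin{lemma}\label{approx}
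There is a $T$-invariant open set $P$ with
\[
D\times(V-0)^{r+1}\ \subset\ P\ \subset\ D\times V^{r+1}
\]
which is a $T$-torsor over a variety $W$ obtained from $X\times\PP(V^{r+1})$ by $r$ blow-ups with smooth centers. In particular, $W\in\V$ if $X\in\V$.
\end{lemma}

\begin{proof}
Let $C$ be a smooth closed subvariety of a smooth variety $M$. The closure of $C\times\Gm$ in $D(M;C)$ is $C\times\A^1$. Its complement is a $\Gm$-torsor over the blow-up of $M$ along $C$. This construction commutes with smooth base change.

Put $D_j=D(X;Z_1,\dots,Z_j)$. We construct open sets $P_j\subset D_j\times V^{r+1}$ which contain the locus where all of $v_0,\dots,v_j$ are non-zero, together with $\Gm^{j+1}$-torsors $P_j\to W_j$. Start with $P_0=X\times(V^{r+1}-0)$ and $W_0=X\times\PP(V^{r+1})$.

Let $C_j\subset D_{j-1}\times V^{r+1}$ be the product of the closure of $Z_j\times\Gm^{j-1}$ with the subspace $\{v_j=0\}$. In the coordinates (\ref{chart}) on $D_{j-1}$ it is given by $v_j=0$ and $u_a=0$ for $a\in S_j$. So it is smooth and invariant under the torus. Its deformation space is $D_j\times V^{r+1}$, which maps to $D_{j-1}\times V^{r+1}$ by forgetting $t_j$ and replacing $v_j$ by $t_jv_j$. The new factor $\Gm$ acts by $(t_j,v_j)\mapsto(s^{-1}t_j,sv_j)$.

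Let $P_j$ be the preimage of $P_{j-1}$ with $C_j\times\A^1$ removed. We have removed only points with $v_j=0$. The subvariety $C_j\cap P_{j-1}$ descends to a smooth closed subvariety of $W_{j-1}$, and $P_j$ is a torsor over the blow-up $W_j$ along it. Take $P=P_r$. The $r+1$ actions of $\Gm$ generate the stated action of $T$.
\end{proof}

\subsection{Extending a natural automorphism}

Fix $\varphi\in\Gamma(R)$, and let $\lambda\in R^\times$ be its action on $H^2(\PP^1)$. Then $\varphi$ acts by $\lambda$ on $H^2(\PP^n)$. Every line bundle on a variety $W\in\V$ is a difference of very ample ones, so $\varphi_W$ multiplies its first Chern class by $\lambda$.

\begin{lemma}\label{torsor}
For every torsor $P\to W$ under a split torus, with $W\in\V$, there is an automorphism $\varphi_P$ of $A(P)\otimes R$ in $\Ho_R$. It is multiplicative in $\varphi$, equals $\varphi_W$ when the torus is trivial, and commutes with all morphisms $P\to P'$ which are equivariant for a homomorphism of tori. If $\varphi=\iota(g)$ and $H^1(P)=0$, then $\varphi_P$ is the action of $g$.
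\end{lemma}

\begin{proof}
Let $M_W$ be the minimal model of $W$. Then $M_W^1=0$ and $M_W^2=H^2(W)$. The standard model of $P$ is
\[
M_W\otimes\Lambda(\tau),\qquad d\tau_\chi=c_1(L_\chi).
\]
Here $\tau$ is the rational character space of the torus, placed in degree one, and $L_\chi$ is the line bundle associated with $\chi$. The degree one part of this model is $\tau$. A morphism of torsors is therefore modelled by a model $F:M_{W'}\to M_W$ of the map of bases, together with the pull-back of characters.

Represent $\varphi_W$ by an automorphism of $M_W\otimes R$. It multiplies $d\tau_\chi$ by $\lambda$. We define $\varphi_P$ by extending it so that it acts by $\lambda$ on $\tau$.

Consider a homotopy $M_{W'}\to M_W\otimes R[s,ds]$ from $F\varphi_{W'}$ to $\varphi_WF$. As $M_W^1=0$, every cocycle of degree two in its target is independent of $s$. So the homotopy is constant on $d\tau'$, and extends to $\tau'$ as a constant homotopy. This proves naturality. Taking $F=\id$ shows that $\varphi_P$ does not depend on the representative.

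Let $\varphi=\iota(g)$. By (N3) the actions of $g$ on $W$ and $P$ are compatible up to homotopy. By homotopy extension, the action on $P$ has a representative which extends $\varphi_W$. If $H^1(P)=0$, then $d$ is injective on $\tau$, and there is only one such extension.
\end{proof}

\begin{proposition}\label{extend}
For all arrangements $(X;Z)$ with $X\in\V$ there are automorphisms $\varphi_D$ of $A(D)\otimes R$ in $\Ho_R$, multiplicative in $\varphi$, with the following properties.

(i) They commute with morphisms of arrangements, and $\varphi_D=\varphi_X$ when $r=0$.

(ii) They act by $\lambda$ on $H^1$ of $\Gm=D({\rm pt};\emptyset)$, and by $\lambda^2$ on $H^3(D(\PP^1;0,\infty))$.

(iii) If $\varphi=\iota(g)$ and no member is empty, then $\varphi_D$ is the action of $g$.
\end{proposition}

\begin{proof}
For a minimal algebra $M$, let $M(\ell)$ be the subalgebra generated in degrees $\le\ell$. Morphisms and homotopies over $R$ restrict to these subalgebras. A map which is an isomorphism on cohomology in degrees $\le\ell+1$ induces an isomorphism on them. Let $M$ and $M'$ be the minimal models of $D$ and $D'$. If $\ell\ge2\dim D$, restriction is a bijection of sets of homotopy classes
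\[
[M',M\otimes R]\lra[M'(\ell),M(\ell)\otimes R],
\]
because the obstructions to extending maps and homotopies lie in $H^{>\ell}(D;R)=0$. So it suffices to construct natural automorphisms of $M(\ell)\otimes R$ which are compatible as $\ell$ varies.

Take $P$ from Lemma \ref{approx} with $N\ge\ell+3$. Its complement in $D\times V^{r+1}$ has codimension $\ge N$. Hence $P\to D$ is an isomorphism on cohomology in degrees $\le2N-2$, and we use it to transport $\varphi_P$ to $M(\ell)\otimes R$.

Let $(f,\nu)$ be a morphism of arrangements, and let $P'$ be constructed from $D'$ and a space $V'\supset V$. The formulas $v'_0=v_0$, $v'_j=v_{\nu(j)}$ define an equivariant map
\[
P^\circ:=D\times(V-0)^{r+1}\lra P'
\]
over $D\to D'$. The complement of $P^\circ/T$ in $W$ has codimension $\ge N$. Since $k$ is infinite, there is a smooth linear section $\Sigma\subset W$ of dimension $N-1$ which lies in $P^\circ/T$. By the Lefschetz theorem $\Sigma\in\V$, and $P|_\Sigma\to P$ is an isomorphism on cohomology in degrees $\le N-2$. Lemma \ref{torsor}, applied to
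\[
P\longleftarrow P|_\Sigma\lra P',
\]
proves naturality. The identity morphism gives independence of $N$, and hence compatibility as $\ell$ varies. For $r=0$, Lemma \ref{torsor} applied to $P\to X$ gives $\varphi_D=\varphi_X$. This proves (i). Part (iii) follows from Lemmas \ref{top}(iv) and \ref{torsor}.

The first claim in (ii) holds because $H^1(P)\subset\tau$. For the second, $W$ is the blow-up of $\PP^1\times\PP(V^3)$ along two disjoint projective spaces. So $H^2(W)$ is spanned by Chern classes and $H^3(W)=0$. Then $d:M_W^3\to{\rm Sym}^2M_W^2$ is injective, and $\varphi_P$ acts by $\lambda^2$ on $M_W^3\oplus(M_W^2\otimes\tau)$. A cocycle of degree three has no component in $\Lambda^3\tau$, since $d$ is injective on $\tau$.
\end{proof}

\section{From homotopy types to motives}\label{retr}

Let $\V^\circ$ be the category of non-empty open subvarieties of varieties in $\V$, with all morphisms between them. A smooth geometrically connected variety belongs to $\V^\circ$ exactly when it is birational to a variety in $\V$. This follows from resolution of singularities and the birational invariance of the fundamental group of smooth projective varieties. So $\V^\circ$ is closed under products, vector bundles, their projectivizations, and deformation spaces.

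\subsection{Relative cohomology}

\begin{lemma}\label{pairs}
Let $\mathcal K$ be $\V$ or $\V^\circ$. Suppose that, for all arrangements with $X\in\mathcal K$, we are given automorphisms of the graded $R$-algebras $H^*(D;R)$. Assume that they commute with morphisms of arrangements and act by $\lambda$ on $H^1(\Gm)$.

Then there are unique automorphisms of $H^*(X,Y;R)$, for all pairs with $X\in\mathcal K$, which commute with pull-backs and make all isomorphisms (\ref{iso}) equivariant. They are compatible with cross products.
\end{lemma}

\begin{proof}
By Lemma \ref{top}(iii) the given automorphisms preserve $H^*(D,\partial D)$. So (\ref{iso}) defines an automorphism of $H^*(X,|Z|)$ for each arrangement. The projections from $D\times D'$ come from morphisms of arrangements, so these automorphisms are compatible with cross products. They do not change if we permute the members. They also do not change if we add an empty member, which multiplies $D$ by $\Gm$.

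Let $f:(X,|Z|)\to(X',|Z'|)$ be a morphism of pairs, and assume that the $Z_i$ are irreducible. Then $f(Z_i)\subset Z'_{j(i)}$ for some $j(i)$. We have strict morphisms
\[
(X;Z_1,\dots,Z_r,\emptyset,\dots,\emptyset)\xrightarrow{\ f\ }
(X';Z'_{j(1)},\dots,Z'_{j(r)},Z'_1,\dots,Z'_{r'})\xleftarrow{\ \id\ }
(X';\emptyset,\dots,\emptyset,Z'_1,\dots,Z'_{r'}).
\]
The second induces the identity of $H^*(X',|Z'|)$. Therefore $f^*$ is equivariant.

Now let $Y\subsetneq X$ be closed. Call $\pi:\widetilde X\to X$ a resolution if it is projective and birational, $\widetilde X$ is smooth, and $\pi^{-1}Y$ is a simple normal crossings divisor. Then $\widetilde X\in\mathcal K$, and the components of the divisor form an arrangement. The map
\[
\pi^*:H^*(X,Y)\lra H^*(\widetilde X,\pi^{-1}Y)
\]
is injective, since $\Q_X\to R\pi_*\Q$ is split by the trace. Choose a resolution $\pi_0$ which is an isomorphism over $X-Y$. Then $\pi_0^*$ is bijective, and we use it to define the automorphism of $H^*(X,Y)$.

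Let $f:(X,Y)\to(X',Y')$ be a morphism. If $f(X)\subset Y'$, then $f^*=0$. Otherwise choose a resolution $\pi$ which factors through $\pi_0$, and such that $f\pi$ factors through $\pi'_0$. By the previous paragraphs $\pi^*$ and $\pi^*f^*$ are equivariant. Since $\pi^*$ is injective, so is the equivariance of $f^*$ established. The same argument shows that the definition is independent of $\pi_0$, and that it agrees with the first definition when $Y=|Z|$. Compatibility with cross products follows by taking the product of two resolutions.
\end{proof}

\subsection{The left inverse}

\begin{theorem}\label{theta}
There is a homomorphism $\Theta:\Gamma(R)\to G(R)$ with $\Theta\iota=\id$. If $\Theta(\varphi)=1$, then $\varphi_D$ acts trivially on $H^*(D,\partial D;R)$ for every arrangement with $X\in\V$.
\end{theorem}

\begin{proof}
We construct $\Theta(\varphi)$ in four steps. Each is multiplicative in $\varphi$.

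\medskip
\emph{Step 1 -- compact supports.} Proposition \ref{extend} and Lemma \ref{pairs}, with $\mathcal K=\V$, give automorphisms of $H^*(X,Y)$ for $X\in\V$. We regard them as automorphisms $\varphi_c$ of $H_c^*(U)$ for $U=X-Y\in\V^\circ$. They do not depend on the compactification, since any two are dominated by a third.

They commute with cross products and with extension by zero from open subsets. They also commute with proper pull-backs, because a proper map extends to a map of suitable compactifications which sends boundary to boundary. If $\dim U=d$, then $H_c^{2d}(U)=H^{2d}(X)$ is spanned by a power of the hyperplane class, so $\varphi_c$ acts on it by $\lambda^d$. By Proposition \ref{extend}(ii), $\varphi_c$ acts trivially on $H^1_c(\Gm)$.

\medskip
\emph{Step 2 -- ordinary cohomology.} Define an automorphism $\varphi^\circ$ of $H^*(U)$ by Poincar\'e duality:
\[
\langle\varphi^\circ a,\varphi_cb\rangle=\lambda^d\langle a,b\rangle .
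\]
It is compatible with cross products and acts by $\lambda$ on $H^1(\Gm)$. We claim that it commutes with $f^*$ for every morphism $f:U\to U'$ in $\V^\circ$. Let $f_*:H_c^*(U)\to H_c^*(U')$ be the transpose of $f^*$. The claim is equivalent to
\begin{equation}\label{gysin}
\varphi_cf_*=\lambda^{e}f_*\varphi_c,\qquad e=\dim U'-\dim U .
\end{equation}

(a) Suppose that $U$ and $U'$ are projective. Then $\varphi^\circ$ is the original action of $\varphi$ on the cohomology rings, and the claim holds.

(b) Suppose that $f$ is the projection from a product onto one factor. Then $f_*$ is integration over the other factor, and (\ref{gysin}) follows from Step 1.

(c) Let $i:U\to\mathcal N$ be the zero section of a vector bundle of rank $e$. Consider the open embedding $j:\mathcal N\to\overline{\mathcal N}=\PP(\mathcal N\oplus\mathcal O)$ and the proper projection $\pi:\overline{\mathcal N}\to U$. Extension by zero $j_*$ is injective, since $i_*$ is bijective and $\pi_*j_*i_*=\id$.

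Choose a compactification $X\in\V$ of $\overline{\mathcal N}$. Let $\zeta\in H^{2e}(X)$ be the class of the closure of $U$. By (a), applied to a resolution of this closure, $\varphi_c\zeta=\lambda^e\zeta$. We have $j_*i_*b=\pi^*b\cup\zeta$, and this class is the pull-back of $\pi^*b\times\zeta$ under the closed embedding $\overline{\mathcal N}\to\overline{\mathcal N}\times X$. So Step 1 gives (\ref{gysin}) for $i$.

(d) Let $f$ be a closed embedding of positive codimension, with normal bundle $\mathcal N$. Glue $D(U';U)$ and $U'\times(\PP^1-0)$ into a family $\overline D\to\PP^1$. It is open in the blow-up of $U'\times\PP^1$ along $U\times0$, so $\overline D\in\V^\circ$. Its fibers over $0$ and $\infty$ are $\mathcal N$ and $U'$. The restrictions $r_0$ and $r_\infty$ from $H_c^*(\overline D)$ to these fibers commute with $\varphi_c$.

We have $\ker r_0\subset\ker r_\infty$. Indeed, a class in $\ker r_0$ comes from $H_c^*(U'\times\A^1)$, and the restriction from this group to a fiber is zero.

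The closed subvariety $U\times\PP^1\subset\overline D$ is transversal to the fibers. Given $b\in H_c^*(U)$, pull it back to $U\times\PP^1$ and push it forward to a class $\beta(b)\in H_c^*(\overline D)$. Then $r_0\beta(b)=i_*b$ and $r_\infty\beta(b)=f_*b$. By (c), the class $\varphi_c\beta(b)-\lambda^e\beta(\varphi_cb)$ lies in $\ker r_0$. Applying $r_\infty$ gives (\ref{gysin}).

Every morphism is the composition of its graph and a projection, so the claim follows. Applied to the diagonal, it shows that $\varphi^\circ$ is a ring automorphism.

\medskip
\emph{Step 3 -- pairs in open varieties.} Deformation spaces of arrangements in $\V^\circ$ belong to $\V^\circ$. So Lemma \ref{pairs}, with $\mathcal K=\V^\circ$, extends $\varphi^\circ$ to $H^*(U,Y)$ for all pairs with $U\in\V^\circ$.

We check that $\varphi^\circ$ is trivial on $H^1(\A^1,\{0,1\})$. The space $D(\A^1;0,1)$ is the quadric $t_1u_1+t_2u_2=1$. The map $(t_1,t_2)$ is a homotopy equivalence from it to $\A^2-0$. The group $H^3(\A^2-0)$ is dual to $H_c^1(\A^2-0)$, and restriction to a line through the origin identifies the latter with $H_c^1(\Gm)$. So $\varphi^\circ$ acts on $H^3(D(\A^1;0,1))$ by $\lambda^2$. By (\ref{iso}) this is what we need.

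\medskip
\emph{Step 4 -- affine pairs.} Let $p=(Y,Y')$ be an affine pair. Choose a closed embedding of $Y$ in an affine variety $U\in\V^\circ$, and put
\[
B=(U\times1)\cup(Y'\times\A^1),\qquad C=B\cup(Y\times0),\qquad p^\sharp=(U\times\A^1,C).
\]
Since $H^*(U\times\A^1,B)=0$, excision and the connecting map give an isomorphism
\[
\kappa:H^i(p)\cong H^i(C,B)\xrightarrow{\ \sim\ }H^{i+1}(p^\sharp).
\]
We use it to transport $\varphi^\circ$ from $H^*(p^\sharp)$ to $H^*(p)$.

Every $U$ embeds in an affine space, and a morphism of pairs extends to the ambient varieties when the ambient variety of the target is an affine space. Hence the result is independent of the embedding and commutes with pull-backs.

If $Y\in\V^\circ$, we may take $U=Y$. Then $p^\sharp=p\times(\A^1,\{0,1\})$, and $\kappa$ is, up to sign, the cross product with a generator of $H^1(\A^1,\{0,1\})$. So in this case we recover the automorphism of Step 3.

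Let $Y\supset Y'\supset Y''$ be a triple embedded in $U$. Its connecting map is $\kappa$ for the pair $(Y',Y'')$, followed by the pull-back along the inclusion $(Y,Y')\times0\to(Y',Y'')^\sharp$. So connecting maps are equivariant.

Finally, let $p_1,p_2$ be affine pairs. Multiplying the construction of $\kappa$ by a fixed pair gives isomorphisms
\[
H^*(p_1\times p_2)\lra H^{*+1}(p_1^\sharp\times p_2)\lra H^{*+2}(p_1^\sharp\times p_2^\sharp).
\]
They are composed of connecting maps and inverses of pull-backs, so they are equivariant. Their composition sends $a\times b$ to $\pm\kappa a\times\kappa b$, with a sign depending only on degrees. Cross products for $p_1^\sharp$ and $p_2^\sharp$ are equivariant by Step 3. Hence so are those for $p_1$ and $p_2$.

By (N2) these automorphisms determine an element $\Theta(\varphi)\in G(R)$.

\medskip
\emph{Step 5 -- the two properties.} Let $\varphi=\iota(g)$. The components of a normal crossings divisor are non-empty, so Proposition \ref{extend}(iii) applies to the arrangements which define $\varphi_c$. The isomorphisms (\ref{iso}) and $\kappa$ and the Poincar\'e pairing are $G$-equivariant by (N1). So each step reproduces the action of $g$, and $\Theta\iota(g)=g$.

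Let $\Theta(\varphi)=1$. By (N2), $\varphi^\circ$ is trivial on $H^*(U)$ for affine $U\in\V^\circ$. In particular $\lambda=1$. By Jouanolou's trick, every $U\in\V^\circ$ is the base of a Zariski locally trivial bundle of affine spaces with affine total space. This total space belongs to $\V^\circ$. Therefore $\varphi^\circ$ is trivial on $H^*(U)$ for all $U\in\V^\circ$, and $\varphi_c$ is trivial by duality. The last assertion now follows from (\ref{iso}).
\end{proof}

\section{Free loop spaces: Proof of Theorem \ref{main}}\label{loop}

Let $X\in\V$, and let $LX$ be the free loop space of $X(\C)$. The ring $H^*(LX;R)$ is the Hochschild homology of $A(X)\otimes R$. So automorphisms of $A(X)\otimes R$ in $\Ho_R$ act on it.

\subsection{Loops and arrangements of diagonals}

The next proof uses the description of path spaces by cohomology relative to partial diagonals. For the fundamental group this description is due to Beilinson; see \cite[\S3]{DG}.

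\begin{proposition}\label{trivial}
Suppose that $\varphi\in\Gamma(R)$ acts trivially on $H^*(D,\partial D;R)$ for all arrangements in varieties of $\V$. Then $\varphi_X$ acts trivially on $H^*(LX;R)$ for every $X\in\V$.
\end{proposition}

\begin{proof}
Fix $m\ge1$. We prove the assertion in degrees $\le m$.

\medskip
\emph{Step 1 -- the varieties.} Let $H_i=\{y_i=0\}$, $0\le i\le m$, be the coordinate hyperplanes in $\PP^m$. On $Y=X^{m+2}\times\PP^m$, with points $(x_0,\dots,x_{m+1};y)$, consider
\[
Z_i=\{x_i=x_{i+1},\ y_i=0\},\qquad0\le i\le m .
\]
The intersection of all the $Z_i$ is empty. Any proper subcollection meets transversally, and its intersection is smooth over $X\times X$ under the map $(x_0,x_{m+1})$. Let $(Y';Z')$ be the part of $(Y;Z)$ over the diagonal of $X\times X$. Both are arrangements. Put
\[
S=D(\PP^m;H),\qquad E=D(Y;Z),\qquad F=D(Y';Z').
\]
These spaces are simply connected by Lemma \ref{top}(iv). Let $o\in S$ be the point where all $y_i$ and all $t_i$ equal $1$. There is a chain of maps
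\begin{equation}\label{chain}
X\xrightarrow{\ \id\times o\ }X\times S\lra F\lra E,
\end{equation}
where the middle map puts all $x_i$ equal. The projection $p:E\to X\times X$ has the section $s$ which sends $(x,x')$ to $(x,\dots,x,x')$, with $y$ and $t$ as in $o$. The composition (\ref{chain}) is the restriction of $s$ to the diagonal. All these maps come from morphisms of arrangements.

By Ehresmann's argument, $(Y;Z)$ is topologically locally trivial over $X\times X$. By Lemma \ref{top}(i), $F$ is therefore the homotopy pull-back of $E$ to the diagonal. Taking homotopy fiber products, we get
\[
\Lambda:=(X\times S)\times_EF\simeq LX\times S,\qquad\Lambda_0:=X\times_EF\simeq LX\times o .
\]

The projection $\mu:\Lambda\to F$ has an explicit description in the topological models. For $y\in\PP^m$ put $b_i=|y_i|^2/\sum_j|y_j|^2$. For a path $\gamma:[0,1]\to X$ put
\begin{equation}\label{eval}
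x_j=\gamma(b_0+\dots+b_{j-1}),\qquad0\le j\le m+1 .
\end{equation}
If $y_i=0$, then $x_i=x_{i+1}$. So (\ref{eval}) induces a map $X^{[0,1]}\times S\to E$ of fibrations over $X\times X$. On constant paths it is the map in (\ref{chain}). Its restriction to loops is $\mu$.

\medskip
\emph{Step 2 -- cohomology classes.} The group $H^j(\PP^m,|H|)=H_c^j(\Gm^m)$ vanishes for $j<m$. For $j=m$ it has rank one and is dual to the simplex $\Delta$ of points with non-negative real coordinates. Let $\sigma\in H^{2m+1}(S,\partial S)$ be the corresponding generator under (\ref{iso}).

We claim that for $a\in H^p(LX)$ with $p\le m$ there is $\widetilde a\in H^*(F,\partial F)$ such that
\begin{equation}\label{lead}
\mu^*\widetilde a\equiv a\otimes\sigma\quad\text{modulo }H^*(LX)\otimes H^{>2m+1}(S).
\end{equation}
The inclusions in Lemma \ref{top}(ii) are natural in the topological models. So under (\ref{iso}) the map $\mu^*$ becomes the pull-back by the evaluation map ${\rm ev}:LX\times(\PP^m,|H|)\to(Y',|Z'|)$ given by (\ref{eval}). It therefore suffices to show that
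\[
H_p(LX)\lra H_{p+m}(Y',|Z'|),\qquad\xi\longmapsto{\rm ev}_*(\xi\times\Delta)
\]
is injective.

By Mayer--Vietoris, the target is computed by the total complex of the diagram $I\mapsto C_*(\bigcap_{i\in I}Z'_i)$, where $I\subsetneq\{0,\dots,m\}$. Forgetting $y$, we map it to the total complex of the diagram
\[
I\longmapsto C_*\bigl(\{x\in X^{\Z/(m+1)}:\ x_i=x_{i+1}\text{ for }i\in I\}\bigr).
\]
This is the diagram of coface maps into the $m$-th term of the standard cosimplicial model $C_*(X^{\bullet+1})$ of $LX$. Its total complex, shifted by $m$, is the partial totalization ${\rm Tot}_m$ \cite[\S1.2.4]{Lu}. The composite map from $C_*(LX)$ is the usual one, given by evaluating loops on simplices.

Since $X$ is simply connected, $C_*(LX)\to{\rm Tot}$ is a quasi-isomorphism \cite{J}. The $j$-th normalized term has homology $H_*(X)\otimes\widetilde H_*(X)^{\otimes j}$, so it contributes only in total degrees $\ge j$. Thus $H_p({\rm Tot})\to H_p({\rm Tot}_m)$ is injective for $p\le m$. This proves (\ref{lead}).

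\medskip
\emph{Step 3 -- an automorphism of $LX\times S$.} We now work in the $\infty$-category opposite to that of commutative DG algebras over $R$. We denote a space and the object $A(-)\otimes R$ by the same letter. By the Eilenberg--Moore theorem, the fiber products above remain fiber products in this category.

By Proposition \ref{extend}, $\varphi$ acts on each term of (\ref{chain}) and commutes with each arrow up to homotopy. Choose one homotopy for each of the three arrows. The chain is a free diagram, so these choices define an automorphism of it. We obtain automorphisms $\Psi$ of $\Lambda$ and $\Psi_0$ of $\Lambda_0$. Up to homotopy, the maps
\[
\Lambda_0\to\Lambda,\qquad\mu:\Lambda\to F,\qquad\Lambda\to S,\qquad c:X\to\Lambda_0
\]
commute with the automorphisms $\Psi_0,\Psi,\varphi_F,\varphi_S,\varphi_X$. Here $c$ is the inclusion of constant loops.

By hypothesis, $\varphi_F$ fixes $\widetilde a$ and $\varphi_S$ fixes $\sigma$. So $\Psi^*$ fixes $\mu^*\widetilde a$ and $1\otimes\sigma$. It preserves each ideal $H^*(LX)\otimes H^{>j}(S)$. It also satisfies $\Psi^*(a\otimes1)\equiv\Psi_0^*a\otimes1$ modulo the ideal with $j=0$. Applying $\Psi^*$ to (\ref{lead}), we find $\Psi_0^*a=a$.

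\medskip
\emph{Step 4 -- identification of $\Psi_0$.} It remains to show that $\Psi_0$ is homotopic to the automorphism $L\varphi_X$ induced by $\varphi_X$. The maps $s$ and $p$ define morphisms in both directions between the diagrams
\[
X\to X\times X\leftarrow X\qquad\text{and}\qquad X\to E\leftarrow F .
\]
They induce mutually inverse equivalences between $LX$ and $\Lambda_0$. So $\Psi_0$, viewed as a self-map of $LX$, is induced by a self-map of the first diagram. By naturality of $\varphi$, its three components are homotopic to $\varphi_X$, $\varphi_X\times\varphi_X$ and $\varphi_X$.

Hence $\Psi_1=(L\varphi_X)^{-1}\Psi_0$ is induced by a self-map of that diagram with identity components. Such a self-map consists of two self-homotopies of the diagonal, that is, of four self-homotopies $z_1,\dots,z_4$ of $\id_X$. For any object $K$, a $K$-point of $LX$ is a pair of paths $\gamma_1,\gamma_2$ from $x$ to $x'$ in $\Map(K,X)$. With suitable orientations of the $z_i$, the map $\Psi_1$ sends the loop $\gamma_1\gamma_2^{-1}$ to
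\[
z_1(x)\,\gamma_1\,z_2(x')\,z_3(x')\,\gamma_2^{-1}\,z_4(x).
\]
A self-homotopy of the identity can be moved along any path, naturally in the path and in $K$. So $\Psi_1$ is homotopic to $\gamma\mapsto z(\gamma(0))\,\gamma$, where $z=z_1z_2z_3z_4$.

We also know that $\Psi_1c\simeq c$. As $\Map(X,LX)$ is the free loop space of $\Map(X,X)$, this says that the loop $z$ is freely null-homotopic. So it is null-homotopic, and $\Psi_1\simeq\id$.
\end{proof}

\subsection{Faithfulness of the action on free loops}

\begin{proposition}\label{faithful}
Let $X\in\V$. An automorphism of $A(X)\otimes R$ in $\Ho_R$ which acts trivially on $H^*(LX;R)$ is the identity.
\end{proposition}

\begin{proof}
Let $n=\dim X$ and $H=H^*(X)$. Since $X$ is formal \cite{DGMS}, its minimal model is the bigraded model $M=\Lambda(V_0\oplus V_1\oplus\cdots)$ of $H$ \cite{HS}. Write $M_j$ for the part of lower degree $j$. The differential maps $M_j$ to $M_{j-1}$. There is a quasi-isomorphism $\rho:M\to H$ which maps $M_0$ onto $H$ and vanishes on $M_j$ for $j>0$. For $j>0$ the space $M_j$ lies in cohomological degrees $>j$.

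Let $\varepsilon$ be the derivation which multiplies $M_j^i$ by $i+j$. It commutes with $d$, and $\rho\varepsilon=\varepsilon_H\rho$, where $\varepsilon_H$ multiplies $H^i$ by $i$. From now on we extend scalars to $R$. Represent the given class by an automorphism $\psi$ of $M$.

By the Hochschild--Kostant--Rosenberg theorem, $H$ and $H^*(\Omega^1_M)$ are natural direct summands of $H^*(LX;R)$, up to shift. So $\psi$ acts trivially on both. We have $\Der(M,M)=\Hom_M(\Omega_M^1,M)$. The module $\Omega^1_M$ is semifree, and Poincar\'e duality is a quasi-isomorphism of $M$-modules $M\to\Hom_R(M,R)[-2n]$. Hence contraction is a perfect pairing
\[
H^0\Der(M,M)\times H^{2n}(\Omega^1_M)\lra H^{2n}.
\]
It is compatible with $\psi$. Therefore $\psi$ acts trivially on $H^0\Der(M,M)$, and
\[
\psi\varepsilon\psi^{-1}-\varepsilon=[d,h']
\]
for a derivation $h'$ of degree $-1$.

Put $\alpha=\rho\psi$ and $h=\rho h'\psi$. Then $h$ is a derivation over $\alpha$, and $\alpha\varepsilon-\varepsilon_H\alpha=hd$. This means that
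\begin{equation}\label{euler}
j\,\alpha=hd\quad\text{on }M_j .
\end{equation}
On $M_0$ we have $\alpha=\rho$, since $\psi$ is trivial on $H$. Suppose that $\alpha\ne\rho$, and let $w>0$ be the least index such that $\alpha(M_w)\ne0$.

Define a derivation $\widetilde h$ of $M$ of degree $-1$ as follows. On $V_{w-1}$ it is a lift of $h$ to $M_0$, and on the other generators it is zero. As $\alpha=\rho$ in lower degrees $<w$, we have $\rho\widetilde h=h$ on $M_{w-1}$.

The derivation $\theta=[d,\widetilde h]$ decreases the lower degree by $w$. So $\exp(-\theta/w)$ is defined. It is homotopic to the identity by the homotopy $\exp(-[d,s\widetilde h]/w)$, with values in $M[s,ds]$. Replace $\psi$ by the homotopic automorphism $\psi\exp(-\theta/w)$. This does not change $\alpha$ in lower degrees $<w$. For $v\in V_w$ it replaces $\alpha(v)$ by $\alpha(v)-h(dv)/w$, which is zero by (\ref{euler}). So the new $\alpha$ vanishes on $M_w$.

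The hypothesis still holds for the new $\psi$, and we can repeat the argument. Since $H$ vanishes above degree $2n$, after finitely many steps we get $\rho\psi=\rho$. Then $\psi$ is the identity in $\Ho_R$.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{periods}}

By Theorem \ref{theta}, $\Theta\iota=\id$. If $\Theta(\varphi)=1$, then Theorem \ref{theta} and Propositions \ref{trivial} and \ref{faithful} give $\varphi=1$. So $\Theta$ is injective, and it is inverse to $\iota$. This proves Theorem \ref{main}. \qed

\medskip
By (N3), an $R$-point of ${\rm Spec}\,\mathcal P$ gives a natural isomorphism as in Corollary \ref{periods}. If an $R$-point exists, both sets in the corollary are torsors under $G(R)=\Gamma(R)$, and the map between them is bijective. This applies to every $\C$-algebra.

Now suppose that a natural isomorphism exists over $R$. Over $R'=R\otimes_k\C$ it comes from a unique point of ${\rm Spec}\,\mathcal P$. The two images of this point over $R'\otimes_RR'$ define the same natural isomorphism, so they coincide. By faithfully flat descent there is an $R$-point, and the previous case applies. \qed

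\section{Motivic correlators: Proof of Theorem \ref{presentation}}\label{cor}

\subsection{The correlator map}

Let $G'$ be the group of tensor automorphisms of the Betti realization of ${\rm gr}^W$. By (N4) it is isomorphic to $G$, and it contains $G^u$.

We use the principle that purity implies functorial formality; compare \cite{CH}. Consider the complexes in $D^b(\mathcal M^{\rm pure})$ whose $i$-th cohomology has weight $i$ for all $i$. By semisimplicity and weights, the mapping spaces between them are discrete. So taking cohomology identifies them with an ordinary tensor category of graded objects. For smooth projective $X$, the algebra ${\rm gr}^W\mathcal A(X)$ belongs to this category. It is therefore isomorphic to $H^*(X)$ with zero differential, naturally in $X$.

Thus $G'(R)$ acts on the objects $H^*(X)\otimes R$ of $\Ho_R$, naturally in smooth projective $X$. By (N4), Theorem \ref{main} takes the form
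\begin{equation}\label{formal}
G'(R)={\rm Aut}\bigl(\V^{\rm op}\to\Ho_R,\ X\mapsto H^*(X)\otimes R\bigr).
\end{equation}
An element lies in $G^u(R)$ exactly when it induces the identity on the cohomology of all $X\in\V$. Indeed, $\Q(-1)=H^2(\PP^1)$. If $Y$ is smooth, projective and equidimensional, then $H^i(Y)(-1)$ is a summand of the cohomology of the blow-up of a large projective space along $Y$.

Let $J$ be a vector space, and let $R=\Q\oplus J$ with $J^2=0$. Then
\begin{equation}\label{tangent}
\Hom(\LM,J)=\ker\bigl(G^u(R)\to G^u(\Q)\bigr).
\end{equation}

Let $Q_Y\to H^*(Y)$ be the bar--cobar resolution. It is cofibrant and functorial. As an algebra, $Q_Y$ is freely generated by the words $\beta_1\otimes\dots\otimes\beta_m$ modulo shuffle products, placed in degree $1+\sum(\deg\beta_i-1)$.

For $f:X\to Y$, let ${\rm D}(f)$ be the zeroth cohomology of the complex of derivations $Q_Y\to H^*(X)\otimes J$ over $f^*$. By Poincar\'e duality on $X$, this complex is a shift of $\Hom(\Harr(H^*(Y),H^*(X)),J)$. The group ${\rm D}(f)$ is the product of its components indexed by the length $m$. The component with $m=1$ consists of the ordinary degree zero derivations $H^*(Y)\to H^*(X)\otimes J$. By (\ref{degree}), the product of the other components is $\Hom(C(f),J)$.

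\begin{lemma}\label{linear}
The automorphisms of $H^*(X)\otimes R$ in $\Ho_R$ which reduce to the identity modulo $J$ correspond bijectively to the classes $\theta_X\in{\rm D}(\id_X)$. The automorphisms given by $\theta_X$ and $\theta_Y$ commute with $f^*$ exactly when $\theta_Xf^*=f^*\theta_Y$ in ${\rm D}(f)$.
\end{lemma}

\begin{proof}
The fibration $\Map(Q_Y,H^*(X)\otimes R)\to\Map(Q_Y,H^*(X))$ has a section. Its fiber over $f^*$ consists of the maps $f^*+\theta$, and the set of components of this fiber is ${\rm D}(f)$. So every class which reduces to $f^*$ has the form $f^*+\theta$. Because of the section, $f^*+\theta$ is homotopic to $f^*$ only if $\theta=0$ in ${\rm D}(f)$.

Since $J^2=0$, we have $(1+\theta_X)f^*(1-\theta_Y)=f^*+(\theta_Xf^*-f^*\theta_Y)$. This gives the second assertion. The case $f=\id$ gives the first.
\end{proof}

Take $J=\LM$. By (\ref{tangent}), the identity of $\LM$ defines an element of $G^u(R)$. By Lemma \ref{linear}, its action on $H^*(X)\otimes R$ is a class in ${\rm D}(\id_X)$. The component of length one vanishes, since $G^u$ acts trivially on cohomology.

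\begin{definition}
The resulting element of $\Hom(C(X),\LM)$ is the motivic correlator map $\Cor_X$.
\end{definition}

This map is dual to the homomorphism from ${\rm Lie}\,G^u$ to the Lie algebra of homotopy classes of derivations. So it respects cobrackets. The Galois group of $\mathcal M^{\rm pure}$ is a subgroup of $G'$, and acts in (\ref{formal}) by ordinary automorphisms of cohomology rings. Conjugation by it shows that $\Cor_X$ is a morphism of pure ind-motives.

\subsection{Simply connected varieties}

Let $K$ be the cokernel of $f^*-f_*$ in Theorem \ref{presentation}, with $X$ and $Y$ running through $\V$. By (\ref{formal}), (\ref{tangent}) and Lemma \ref{linear}, composition with the maps $\Cor_X$ identifies $\Hom(\LM,J)$ with the set of families $\theta_X\in\Hom(C(X),J)$ such that $\theta_X$ and $\theta_Y$ induce the same map on $C(f)$ for every $f:X\to Y$. This set is $\Hom(K,J)$. As $J$ is arbitrary, $\Cor:K\to\LM$ is an isomorphism.

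\subsection{Arbitrary smooth projective varieties}

Let $K'$ be the cokernel formed with all smooth projective geometrically connected varieties. The action of $G^u$ is natural for all of them. So Lemma \ref{linear} gives the relations (\ref{proj}), and the isomorphism above factors as $K\to K'\to\LM$. It remains to show that $K\to K'$ is surjective.

Let $z\in C(X)$, and put $H=H^*(X)$. Fix a projective embedding of $X$, with hyperplane class $h_X$. Let $h$ and $e$ be variables of degree two. Consider the algebra
\[
B=\Q[h]\oplus eH[e],
\]
in which $h$ acts on the second summand as $h_X$. The homomorphism $B\to H[e]$ sending $h$ to $h_X$ becomes an isomorphism when $e$ is inverted. In characteristic zero Harrison homology is Andr\'e--Quillen homology, and so commutes with localization. Hence
\[
H_*\Harr(B,H[e])\lra H_*\Harr(H[e],H[e])
\]
becomes an isomorphism when $e$ is inverted in the coefficients. Thus, for all large $c$, the class $e^{c-1}z$ in the target is the image of a class $z_B$.

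Enlarge the ambient projective space so that $X$ has such a codimension $c\ge2$. Let $W\in\V$ be its blow-up along $X$. Let $j:E\to W$ be the exceptional divisor and $\pi:E\to X$ its projection. Define $H[e]\to H^*(E)$ by $\pi^*$ and by $e\mapsto j^*[E]$. Define $B\to H^*(W)$ by sending $h$ to the hyperplane class and $e^i\alpha$ to $j_*(e^{i-1}\pi^*\alpha)$. Since $j^*j_*b=eb$, this is a ring homomorphism, and the two compositions $B\to H^*(E)$ agree.

So $z_B$ gives a class in $C(j)$, and $e^{c-1}z$ gives a class in $C(\pi)$. These two classes have the same image in $C(E)$. The image of the second in $C(X)$ is $(-1)^{c-1}z$, because $\pi_*e^{c-1}=(-1)^{c-1}$. The relations for $\pi$ and for $j$ therefore identify $z$ in $K'$ with an element of $C(W)$. This completes the proof of Theorem \ref{presentation}. \qed

\end{document}
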